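# On the Uncomputability of the Capacity of Cloud Radio Access Networks with Two Oblivious Relays

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the uplink of a cloud radio access network whose relays do not know the users' codebooks. Estella Aguerri, Zaidi, Caire and Shamai found a single-letter expression for its capacity region when the relay outputs are conditionally independent given the inputs, and left the general discrete memoryless case open. We show that the general case has no computable characterization, even with one user and two relays. For any fixed $\beta$, no algorithm can tell channels of capacity $\log|\mathcal X|$ from channels of capacity at most $\log|\mathcal X|-\beta$. In particular, compress-and-forward and noisy network coding can be arbitrarily far from capacity. Two relays is the smallest number for which this can happen. The proof also shows that the ordinary capacity of the primitive diamond channel, and the rate region of two-encoder function computation, are uncomputable.

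## I. Introduction

In a cloud radio access network (CRAN), relays observe the users' transmissions and describe them to a central processor (CP) over rate-limited links. The relays are *oblivious* if they must work without the users' codebooks. Sanderovich *et al.* [3] modeled this constraint by randomized encoding, and Simeone *et al.* [4] added time-sharing.

The principal capacity result for this model is due to Estella Aguerri, Zaidi, Caire and Shamai [1, Theorem 1]. Building on the logarithmic-loss converse of Courtade and Weissman [6], they proved that compress-and-forward with joint decoding and noisy network coding [5] are optimal when the relay outputs are conditionally independent given the inputs. For other channels they gave inner and outer bounds, and suggested that the two-relay case might be tractable. The journal version [2] lists that case as open too.

Dependence is known to favor algebraic codes, as in the Körner–Marton problem [7]. Recent work gives structured schemes for correlated Gaussian noises [8], improved converses for codebook-aware relays [9], and the two-encoder rate region for linear functions of linear observations [10]. None of these settles the general problem.

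In this paper we settle it in the negative. With one user and two relays, no algorithm approximates the capacity within any fixed number of bits. Hence neither the formula of [1] nor any other computable formula extends to all channels.

Undecidability has been established before for channels with memory [11], for exact feasibility questions about networks and entropy vectors of unbounded size [12], [13], and in quantum settings [14]. Here the channel is classical and memoryless, the network has four nodes, the error criterion is the usual one, and even approximation is impossible. We know of no earlier result of this kind.

*Notation:* We write $[n]=\{1,\dots,n\}$. Logarithms are binary unless stated otherwise. For a set $\mathcal T$ of coordinates, $\mathbb F^{\mathcal T}$ is the space of vectors supported on $\mathcal T$. The coset of $Z$ modulo a subgroup $V$ is written $Z\bmod V$. The fraction of points fixed by a permutation $\sigma$ is $\operatorname{fix}(\sigma)$.

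## II. System Model

It suffices to consider one user. The channel $p(y_1,\dots,y_K|x)$ is memoryless and has finite alphabets. Relay $k$ maps $Y_k^n$ to an index $J_k\in[2^{nC_k}]$. From these indices the CP must decode a uniform message of rate $R$ with vanishing error probability.

### A. Oblivious and Codebook-Aware Relaying

In the oblivious model of [1], all terminals know an i.i.d. time-sharing sequence $Q^n$. The codewords are drawn independently from $\prod_i p(x_i|q_i)$. The codebook is given to the user and the CP but not to the relays, and the error probability is averaged over it. We denote the capacity by $C_{\rm obl}$.

Let $C_{\rm aw}$ be the ordinary capacity, where one deterministic code is known to all terminals. For $K=2$ this is the capacity of the primitive diamond channel. Fixing a good realization of the codebook and of $Q^n$ shows that
$$C_{\rm obl}\le C_{\rm aw}\le\log|\mathcal X|.$$

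### B. Computable Characterizations

An *instance* is a channel with rational transition probabilities, together with rational link capacities. A real function of instances is *computable* if an algorithm evaluates it to any requested precision.

A single-letter or finite-letter formula is computable if it is built from maxima and minima of information terms over auxiliary variables with computable cardinality bounds. By the standard support lemma, this includes the compress-and-forward rate
$$R_{\rm CF}=\max\ \min_{\mathcal S\subseteq[K]}\Big\{\sum_{k\in\mathcal S}C_k-I(Y_{\mathcal S};U_{\mathcal S}|X,U_{\mathcal S^c},Q)+I(X;U_{\mathcal S^c}|Q)\Big\},$$
where the maximum is over $p(q)p(x|q)\prod_k p(u_k|y_k,q)$. By [1], $R_{\rm CF}\le C_{\rm obl}$, with equality if the outputs are conditionally independent given $X$.

## III. Main Results

### A. Uncomputability of the Capacity

**Theorem 1.** *Fix an integer $\beta\ge1$. No algorithm, given an instance with one user and two relays and the promise that one of the following holds, decides which one:*

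1. *$C_{\rm obl}=C_{\rm aw}=\log|\mathcal X|$;*
2. *$C_{\rm obl}\le C_{\rm aw}\le\log|\mathcal X|-\beta$.*

**Proof:** See Section IV-D. The converse on which it rests is proved in Section V. ∎

**Corollary 1.** *For every computable function $R^*$, both $|C_{\rm obl}-R^*|$ and $|C_{\rm aw}-R^*|$ are unbounded over two-relay instances. In particular, $C_{\rm obl}-R_{\rm CF}$ is unbounded.*

**Proof:** If either difference were bounded, evaluating $R^*$ would decide the problem of Theorem 1 for large $\beta$. ∎

**Corollary 2.** *Suppose that two encoders observe the components of a finite memoryless source $(Y_1,Y_2)$ with rational pmf, and that a decoder must recover a given symbolwise function of the pair with vanishing block error probability. No algorithm distinguishes the case in which a given rate pair $(C_1,C_2)$ is achievable from the case in which $(C_1+1,C_2+1)$ is not.*

The proof is also in Section IV-D.

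**Remark 1.** The numbers of users and relays in Theorem 1 are optimal. With one relay, conditional independence holds trivially and [1] gives a computable formula. Adding idle terminals extends Theorem 1 to any number of users and any $K\ge2$.

**Remark 2.** The proof constructs channels on which a good relay code must essentially pair up symbols from different times. Such a pairing is a tuple of permutations of the time indices, and the required link rate records their fixed-point statistics.

Several ingredients adapt known ideas. The relays share a linear code as in [7]. Mixing characteristics is reminiscent of [25]. The table lookup is the index gadget of communication complexity [23]. Revealing coordinates to simplify a code is akin to pinning [26]. The dyadic pigeonhole step follows the asymmetric Balog–Szemerédi–Gowers argument [24]. Fact 2 below, in characteristic two, has been applied to Reed–Muller codes in [22].

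### B. Results Used in the Proof

A *subgroup test* is specified by words $w_1,\dots,w_k$ in finitely many generators and their inverses, and by a function $\varphi:\{0,1\}^k\to[0,1]\cap\mathbb Q$. Let the generators act as permutations of a finite set, and let $v$ be a uniform point of that set. The value of this action is
$$\mathbb E\,\varphi(1[w_1v=v],\dots,1[w_kv=v]).$$
The *sofic value*, denoted $\rm val$, is the supremum over all finite actions.

**Fact 1** (Bowen, Chapman, Lubotzky and Vidick [15], together with [16], strengthening [17]). No algorithm, given a subgroup test and a rational $\lambda>0$, approximates $\rm val$ within $\lambda$.

For random variables in a finite abelian group, let $\mathrm d[A;B]=H(\tilde A-\tilde B)-\frac12H(A)-\frac12H(B)$, where $\tilde A,\tilde B$ are independent copies of $A,B$.

**Fact 2** (entropic polynomial Freiman–Ruzsa theorem [18, Theorem 1.3]). There is an absolute constant $c_*$ such that, in a group of exponent $e$, every pair $A,B$ admits a subgroup $V$ with $\mathrm d[A;\mathrm{Unif}(V)]\le c_*e^3\,\mathrm d[A;B]$.

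**Fact 3** (entropic Balog–Szemerédi–Gowers lemma [20], in the form of [19, Appendix A]). For jointly distributed $A,B$ with sum $\Lambda$,
$$\sum_{z}\Pr\{\Lambda=z\}\,\mathrm d[(A|\Lambda=z);(B|\Lambda=z)]\le 3I(A;B)+2H(\Lambda)-H(A)-H(B).$$

**Fact 4** (Marton's coupling [21]). If a law on $n$-sequences has relative entropy at most $nx$ with respect to a product law, the two can be coupled to differ in at most $n\sqrt x$ positions on average.

A *record* of such a coupling marks the positions of disagreement and attaches one of $M$ labels to each. The binary entropy function is at most $2\sqrt{\cdot}$, so a record has entropy at most $n\omega_M(x)$, where
$$\omega_M(x)=2x^{1/4}+x^{1/2}\log M.$$
By concavity, the same holds when $nx$ bounds a conditional relative entropy.

We also use Shearer's inequality. If a random set $\mathcal A$, independent of $(\xi,Y)$, contains each coordinate with probability $\alpha$, then $H(\xi_{\mathcal A}|\mathcal A,Y)\ge\alpha H(\xi|Y)$.

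## IV. A Class of CRANs with Dependent Outputs

### A. A Normal Form for Subgroup Tests

**Lemma 1.** *From a subgroup test one can compute a directed acyclic graph on a set $[d]$, a family $\mathcal W$ of directed paths, and rationals $c_0$ and $(c_w)_{w\in\mathcal W}$, with the following properties. Each $w=(j_1,\dots,j_k)\in\mathcal W$, $k\ge1$, is the unique shortest path from $j_1$ to $j_k$. Moreover, ${\rm val}=\sup F(\sigma)$, where*
$$F(\sigma)=c_0+\sum_{w\in\mathcal W}c_w\operatorname{fix}(\sigma_w),\qquad \sigma_w=\sigma_{j_k}\cdots\sigma_{j_1},$$
*and the supremum is over all $n$ and all permutations $\sigma_1,\dots,\sigma_d$ of $[n]$.*

**Proof:** We first make the objective linear in fixed-point fractions, using a sign flip as in [16]. Add generators $u,t_1,\dots,t_k$. Call a point $v$ *good* if $u^2v=v\ne uv$ and, for every $j$, the permutation $t_j$ preserves $\{v,uv\}$ and fixes $v$ exactly when $w_j$ does. Put
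$$\begin{aligned}
\alpha_j&=1-\operatorname{fix}(t_j)-\operatorname{fix}(u^{-1}t_j)+\operatorname{fix}(u),\\
\alpha_j'&=\operatorname{fix}(t_j)+\operatorname{fix}(w_j)-2\operatorname{fix}(t_j^{-1}w_j)+2\operatorname{fix}(u^{-1}w_j)+2\alpha_j .
\end{aligned}$$
The fraction of points with $t_jv\notin\{v,uv\}$ is at most $\alpha_j$. The fraction with $t_jv=w_jv\neq v$ is therefore at most $\operatorname{fix}(u^{-1}w_j)+\alpha_j$. Hence the fraction fixed by exactly one of $t_j,w_j$ is at most $\alpha_j'$. The fraction of points that are not good is thus at most
$$\Pi=\operatorname{fix}(u)+1-\operatorname{fix}(u^2)+\sum_j(2\alpha_j+\alpha_j').$$

By Fourier expansion, there are rationals $a_{\mathcal A}$ with
$$\varphi(y)=\sum_{\mathcal A\subseteq[k]}a_{\mathcal A}\,1\Big[\sum_{j\in\mathcal A}(1-y_j)\text{ is even}\Big].$$
The product $t_{\mathcal A}=\prod_{j\in\mathcal A}t_j$ fixes a good point exactly when an even number of the $w_j$, $j\in\mathcal A$, move it. Consequently
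$$F_1=\sum_{\mathcal A}a_{\mathcal A}\operatorname{fix}(t_{\mathcal A})-\Big(1+\sum_{\mathcal A}|a_{\mathcal A}|\Big)\Pi\ \le\ {\rm val}.$$
Conversely, take two copies of any action. Let $u$ swap the copies, and let $t_j$ swap them over the points moved by $w_j$. Then $\Pi=0$ and $F_1$ is the value of that action. Thus $\sup F_1={\rm val}$.

Now write $F_1=b_0+\sum_w b_w\operatorname{fix}(w)$, with nonempty words $w$. For each generator $s$, add the unreduced word $ss^{-1}$ with coefficient zero. Create a vertex for every occurrence of a letter in a word, and join the occurrences of each word into a path, in the order in which they act. For every letter $x$, counting $s$ and $s^{-1}$ as different letters, add a sink $\bar x$ with an arc from each occurrence of $x$. Let $\mathcal W$ consist of the word paths and these arcs. The graph is acyclic, and every member of $\mathcal W$ is the unique shortest path between its ends.

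Let $\Pi'$ be the sum of $1-\operatorname{fix}(\sigma_w)$ over the arcs into sinks and the added words $ss^{-1}$. Given $\sigma$, let $s$ act as $\sigma_{\bar s}^{-1}$. The permutation at any occurrence of a letter then differs from the action of that letter on a fraction at most $4\Pi'$ of the points. So
$$F=b_0+\sum_w b_w\operatorname{fix}(\sigma_w)-4\Big(\sum_w|b_w|\,|w|\Big)\Pi'\ \le\ \sup F_1 .$$
Assigning $x$ to each occurrence of $x$, and $x^{-1}$ to $\bar x$, gives $\Pi'=0$ and $F=F_1$. ∎

### B. The Noise Subspace

Fix the data of Lemma 1 and a prime $p$, and let $\mathbb F=\mathbb F_p$. Each channel use has $2d$ coordinates, called *ports*: one left port and one right port of each *type* $j\in[d]$. Set
$$b=\frac1{1000d},\qquad a=\frac{1-b}2 .$$
We use two kinds of gadgets, each occupying two ports.

- For each arc $j\to j'$, a *link* occupies right port $j$ and left port $j'$. It is proposed with probability $\varepsilon$.
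- For each $w=(j_1,\dots,j_k)\in\mathcal W$, a *probe* occupies left port $j_1$ and right port $j_k$. It is proposed with probability $|c_w|\varepsilon^{d-k+1}$.

Proposals are independent. The rational $\varepsilon>0$ is small enough that their probabilities sum to some $\varepsilon'\le(b/2)^{2d}$. A proposed gadget is *installed* if it shares no port with another proposed gadget.

Each port that is not in an installed link is then declared *open* with probability $a$. These decisions are independent, with one exception: the two ports of an installed probe are both open with probability $2a^2$ if $c_w>0$, and with probability $0$ if $c_w<0$.

The *noise subspace* of $\mathbb F^{2d}$ is spanned by the unit vectors of the open ports and, for each installed link, the sum of the unit vectors of its two ports. All probabilities are rational, so we can write this subspace as $\mathcal G_S$ with $S$ uniform on a finite set. Let $\mu=\mathbb E\dim\mathcal G_S$. For $n$ channel uses let $\mathcal G=\bigoplus_i\mathcal G_{S_i}$, with independent $S_i$, and let $\mathcal L$ and $\mathcal R$ be the sets of $nd$ left and $nd$ right ports.

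A *matching code* is the span of vectors $e_u+\kappa_{uv}e_v$, $\kappa_{uv}\ne0$, where $uv$ ranges over the edges of a matching between $\mathcal L$ and $\mathcal R$. It is *typed* if the matching is perfect and each edge joins ports of the same type. Define
$$\Psi=\sup_n\ \max_{V\text{ typed}}\ \frac1n\,\mathbb E\dim(V\cap\mathcal G).$$

**Lemma 2.** *(a) The numbers $\mu$ and $\Psi$ do not depend on $p$. Given a rational $\lambda>0$, one can compute $\varepsilon$ and rationals $\psi_0$ and $\psi_1>0$ such that*
$$|\Psi-\psi_0-\psi_1{\rm val}|\le\psi_1\lambda/4.\tag{1}$$

*(b) Let $\mathcal T^+$ and $\mathcal T^-$ contain each port independently with probability $1/2$ and $(1-b)^2/2$, respectively. There is a coupling with $\mathcal G\subseteq\mathbb F^{\mathcal T^+}$, and one with $\mathbb F^{\mathcal T^-}\subseteq\mathcal G$.*

**Proof:** (a) A typed code joins left port $j$ at time $i$ to right port $j$ at time $\sigma_j(i)$, for some permutations $\sigma_j$. Its edges and the installed links form disjoint chains. No chain closes into a cycle, because the graph of Lemma 1 is acyclic. Thus the number of chains is $nd$ minus the number of installed links. Each chain contributes one to $\dim(V\cap\mathcal G)$ if both of its end ports are open, and zero otherwise. This count does not involve $p$ or the multipliers $\kappa_{uv}$.

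Both ends of a chain are open with probability $a^2$, unless they are the two ports of one installed probe $w$. In that case the probability is $a^2(1+\operatorname{sgn}c_w)$.

Consider the event that probe $w=(j_1,\dots,j_k)$ is installed at time $i$ and that its ports are the ends of one chain. The chain can follow the types of $w$ only if $\sigma_w(i)=i$. It then needs the probe and $k-1$ specified links, which occupy distinct ports even if some times coincide. All are proposed with probability $|c_w|\varepsilon^d$. Given this, all are installed with probability at least $1-d\varepsilon'$. Every other route from $j_1$ to $j_k$ needs at least $k$ links, and there are at most $2^d$ routes.

Let $\bar l$ be the expected number of installed links per channel use. We obtain
$$\Big|\frac1n\mathbb E\dim(V\cap\mathcal G)-a^2(d-\bar l)-a^2\varepsilon^d\big(F(\sigma)-c_0\big)\Big|\le a^2\varepsilon^d(d\varepsilon'+2^d\varepsilon)\sum_w|c_w| .$$
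Take suprema, set $\psi_1=a^2\varepsilon^d$, and choose $\varepsilon$ small.

(b) At a time with no proposal, the noise subspace is spanned by an i.i.d. set of ports of density $a$. Adding an independent set of density $b/(1+b)$ gives density $1/2$. Removing an independent set of density $b$ gives density $(1-b)^2/2$. Either auxiliary set contains all $2d$ ports with probability at least $(b/2)^{2d}\ge\varepsilon'$. Couple it to the proposals so that it contains all ports whenever a gadget is proposed. ∎

### C. The Channel

Choose distinct primes $q_1,\dots,q_d>p$, and put
$$\Gamma=\mathbb F^d\times\prod_{j=1}^d\mathbb Z_{q_j},\qquad E=\Gamma\times\Gamma .$$
Let $\pi:E\to\Gamma$ be the projection on the first factor. For $A\in\mathbb F^d$, let $[A]\in\prod_j\mathbb Z_{q_j}$ be obtained by reading each $A_j$ as an integer in $\{0,\dots,p-1\}$. For $Z=(A,B)\in\mathbb F^{2d}$, with $A$ on the left ports and $B$ on the right ports, define
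$$\iota(Z)=\big((A,[B]),\,(B,[A])\big)\in E .$$
Both $\pi$ and $\iota$ act symbolwise on sequences.

The input is $X=(N,U,\Theta)$, where $\Theta=(D,S,O)$. It consists of an index $N\in[m]$, a symbol $U\in\Gamma$, a table $D\in\Gamma^m$, a value $S$ selecting the noise subspace, and an offset $O\in\mathbb F^{2d}$. The channel draws $Z$ uniformly from $O+\mathcal G_S$ and outputs
$$Y_1=(N,W),\qquad Y_2=(\Theta,Z),\qquad\text{where } W=(D(N),U)+\iota(Z).\tag{2}$$
Thus relay 1 sees $U$ corrupted by interference, along with a masked copy of the interference. Relay 2 sees the interference but not $U$.

Let $c_1=\log(m|\Gamma|)$, and let $c_2$ be the logarithm of the alphabet size of $\Theta$. Then $\log|\mathcal X|=c_1+c_2$.

**Theorem 2.** *One can compute $m$ and a rational $\gamma>0$ such that channel (2) has the following properties.*

*(a) If $C_1>c_1$ and $C_2>c_2+(\mu-\Psi)\log p+d$, the CP can recover a uniform $X^n$ with vanishing error probability, and $C_{\rm obl}=\log|\mathcal X|$.*

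*(b) If $C_1\le c_1+\gamma$ and $C_2\le c_2+(\mu-\Psi)\log p-1$, then for every $n$, every distribution of $X^n$ and all relay maps,*
$$I(X^n;J_1,J_2)\le n(\log|\mathcal X|-\gamma).$$

**Proof of the direct part:** Choose a typed code $V$ of length $n_0$, with all multipliers equal to one, that nearly attains $\Psi$. Use it on successive blocks.

The value of $Z$ at a port of type $j$ enters $W$ twice, once modulo $p$ and once modulo $q_j$. For each edge and each of these two moduli, relay 1 sends the difference of the two corresponding entries of $W$. It also sends $N$. This takes rate $c_1$.

Relay 2 losslessly compresses $\Theta$ together with the integer differences of $Z$ across the edges. Given its residue modulo $p$, each difference has at most two possible values. The entropy per block is therefore at most
$$n_0c_2+\big(n_0\mu-\mathbb E\dim(V\cap\mathcal G)\big)\log p+n_0d .$$

The CP knows $D(N)$ and the integer differences. Removing them from the symbols of relay 1 leaves every coordinate of $U$, up to a known sign. So the CP recovers $X^n$. With a uniform random codebook, this identifies the message at any rate below $\log|\mathcal X|$. The relays never use the codebook. ∎

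Part (b) is proved in Section V.

### D. Proofs of Theorem 1 and Corollary 2

Given a subgroup test and rationals $\tau,\lambda\in(0,1]$, apply Lemmas 1 and 2. Choose $p$ with $\psi_1\lambda\log p\ge4(d+1)$, and take $m,\gamma$ from Theorem 2. Put $\psi=\psi_0+\psi_1(\tau-\lambda/2)$. Choose rational $C_1,C_2$ with
$$c_1<C_1<c_1+\gamma,\qquad |C_2-c_2-(\mu-\psi)\log p|<1 .$$
If ${\rm val}\ge\tau$, then (1) gives $(\Psi-\psi)\log p\ge d+1$, and Theorem 2(a) applies. If ${\rm val}\le\tau-\lambda$, then $(\psi-\Psi)\log p\ge d+1$, and Theorem 2(b) applies.

Now take $\lceil\beta/\gamma\rceil$ parallel copies of the channel, and multiply $C_1,C_2$ by the same number. Part (b) allows arbitrary input distributions, so it applies to the product channel, with a gap of at least $\beta$. By Fano's inequality, the two cases become the two alternatives of Theorem 1.

Suppose that an algorithm distinguished them. For integer $1/\lambda$, run it in parallel on $\tau=\lambda,2\lambda,\dots,1$. At most one of these instances violates the promise, so we may stop when all but one have answered. The number of answers "1", multiplied by $\lambda$, is within $2\lambda$ of $\rm val$. This contradicts Fact 1 and proves Theorem 1.

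For Corollary 2, let $X$ be uniform and take $\beta=3$. By (2), $X$ is a function of $(Y_1,Y_2)$. In the first case it is recoverable at rates $(C_1,C_2)$. In the second, one extra bit per symbol on each link raises $I(X^n;J_1,J_2)$ by at most $2n+O(1)$, which is not enough. ∎

## V. Proof of the Converse Part of Theorem 2

We first prove a stability result for linear codes, then the converse for group codes, and finally reduce arbitrary codes to group codes. Superscripts $n$ on random sequences are omitted.

### A. Nearly Extremal Linear Codes

**Lemma 3.** *Let $V_0\subseteq\mathbb F^{\mathcal L\cup\mathcal R}$ be a subspace. Put $g(\mathcal T)=\dim(V_0\cap\mathbb F^{\mathcal T})$ and*
$$\Delta=\tfrac14\big(\dim V_0+g(\mathcal L)+g(\mathcal R)\big)-\mathbb E\,g(\mathcal T^+).$$
*Some matching code $V'$ satisfies*
$$\dim(V_0\cap V')\ge\dim V_0-g(\mathcal L)-g(\mathcal R)-48\Delta .$$

**Proof:** The increment $g_u(\mathcal T)=g(\mathcal T\cup\{u\})-g(\mathcal T)$, $u\notin\mathcal T$, lies in $\{0,1\}$ and is nondecreasing in $\mathcal T$.

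Reveal membership in $\mathcal T^+$ one port at a time, in an adaptive order. At each stage let $\mathcal O$ be the revealed members, and let $\mathcal L',\mathcal R'$ be the unrevealed ports. Consider the potential
$$\tfrac14\big[g(\mathcal O)+g(\mathcal O\cup\mathcal L')+g(\mathcal O\cup\mathcal R')+g(\mathcal O\cup\mathcal L'\cup\mathcal R')\big].$$
Its expected total decrease, once all ports are revealed, is $\Delta$. Revealing $u\in\mathcal L'$ decreases it in expectation by
$$\frac18\sum_{\mathcal B\in\{\emptyset,\mathcal R'\}}\Big[g_u\big(\mathcal O\cup\mathcal B\cup(\mathcal L'\setminus\{u\})\big)-g_u(\mathcal O\cup\mathcal B)\Big],\tag{3}$$
where the sum always has two terms. The same holds for right ports. Call $u$ *settled* if this decrease is zero. Otherwise the decrease is at least $1/8$.

Let $V_1$ be the projection of $V_0\cap\mathbb F^{\mathcal O\cup\mathcal L'\cup\mathcal R'}$ on the unrevealed ports. For a set $\mathcal T$ of such ports,
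$$\dim(V_1\cap\mathbb F^{\mathcal T})=g(\mathcal O\cup\mathcal T)-g(\mathcal O).$$

Suppose that all unrevealed ports are settled. By (3) and monotonicity, the increments of $\mathcal T\mapsto g(\mathcal O\cup\mathcal B\cup\mathcal T)$ on subsets of $\mathcal L'$ do not depend on $\mathcal T$, for either choice of $\mathcal B$. Hence both $V_1\cap\mathbb F^{\mathcal L'}$ and the projection of $V_1$ on $\mathcal L'$ are coordinate subspaces. The same is true on the right. It follows that
$$V_1=\mathbb F^{\mathcal L_0}\oplus\mathbb F^{\mathcal R_0}\oplus\operatorname{graph}(\mathbf M),$$
where $\mathbf M$ is an invertible matrix from a set of left ports disjoint from $\mathcal L_0$ to a set of right ports disjoint from $\mathcal R_0$.

Suppose that column $u$ of $\mathbf M$ has two nonzero entries, and reveal $u$. With probability $1/2$ it is a member. The new $V_1$ then meets $\mathbb F^{\mathcal R'}$ in $\mathbb F^{\mathcal R_0}\oplus\operatorname{span}(\mathbf Me_u)$. This is not a coordinate subspace, so some port is unsettled.

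We therefore reveal an unsettled port if there is one, otherwise such a port $u$ if there is one, and otherwise stop. The expected number of steps of the first kind is at most $8\Delta$. That of the second kind is at most twice as large. So some outcome stops after $k\le24\Delta$ steps. At that point $V'=\operatorname{graph}(\mathbf M)$ is a matching code.

The space $V_0\cap\mathbb F^{\mathcal L'\cup\mathcal R'}$ lies in $V_1$ and has dimension at least $\dim V_0-k$. The codimension of $V'$ in $V_1$ is
$$|\mathcal L_0|+|\mathcal R_0|\le g(\mathcal O\cup\mathcal L')+g(\mathcal O\cup\mathcal R')\le g(\mathcal L)+g(\mathcal R)+k .$$
The claim follows. ∎

### B. Group Codes

**Lemma 4.** *Let $(S,O)$ be uniform, and let $Z$ be drawn by the channel. For every subgroup $V\le E^n$,*
$$H(\iota(Z)\bmod V\,|\,S,O)\ge n(\mu-\Psi)\log p-\log|V\cap\ker\pi| .$$

**Proof:** In this proof entropies are to base $p$. Put $P=\iota(Z)\bmod V$ and $\nu=\log_p|V\cap\ker\pi|$. The vector $Z=(A,B)$ is uniform and independent of $S$, and given $(S,O)$ it is uniform on a coset of $\mathcal G$. Hence
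$$H(P|S,O)=n\mu-\mathbb E\,H(Z|P,Z\bmod\mathcal G),$$
where the expectation is over $\mathcal G$. We must show that this expectation is at most $n\Psi+\nu$.

*Step 1: Splitting the group.* The primes are distinct, so $V=V_0\times V_1\times\dots\times V_d$, where $V_0\le\mathbb F^{\mathcal L\cup\mathcal R}$ and $V_j\le\mathbb Z_{q_j}^{2n}$. In particular, $P$ determines $Z\bmod V_0$. Define $g$ as in Lemma 3, and let $A_j,B_j$ be the subvectors of type $j$.

We have $V_0\cap\ker\pi=V_0\cap\mathbb F^{\mathcal R}$. Also, $(B_j,P)$ leaves at most $|V_j\cap\ker\pi|$ possibilities for $A_j$. Thus
$$g(\mathcal R)+\sum_{j=1}^dH(A_j|B_j,P)\le\nu,\qquad \dim V_0\le nd+\nu.\tag{4}$$

*Step 2: Approximation by a typed code.* Let $h(\mathcal T)=H(Z|P,Z_{\mathcal T^c})$, and define $\delta$ by
$$\mathbb E\,h(\mathcal T^+)=\tfrac14(nd+2\nu-\delta).\tag{5}$$
The function $h$ is supermodular and $h(\emptyset)=0$. Pairing subsets with their complements, first in $\mathcal L$ and then in $\mathcal R$, gives
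$$4\,\mathbb E\,h(\mathcal T^+)\le H(Z|P)+h(\mathcal L)+h(\mathcal R).$$
By (4), $h(\mathcal L)+h(\mathcal R)\le h(\mathcal L)+g(\mathcal R)\le\nu$. Therefore
$$\dim V_0\ge H(Z|P)\ge nd+\nu-\delta,$$
$$H(P|Z\bmod V_0)=\dim V_0-H(Z|P)\le\delta .$$
So $\delta\ge0$ and $h\le g\le h+\delta$. It follows that $g(\mathcal L)+g(\mathcal R)\le\nu+\delta$ and, using (4) and (5), that $\Delta\le\delta/2$.

Lemma 3 now gives a matching code that meets $V_0$ in dimension at least $nd-26\delta$. Extend it to a perfect matching code $V''$, and put $P''=Z\bmod V''$. Then $H(Z\bmod V_0|P'')\le26\delta$, and so $H(P|P'')\le27\delta$.

The number of left ports of type $j$ that are matched to another type equals
$$H(A_j|B_j,P'')\le H(A_j|B_j,P)+27\delta .$$
By (4), rewiring at most $\nu+27d\delta$ edges yields a typed code $V'$. With $P'=Z\bmod V'$, we get
$$H(P|P')\le H(P|P'')+H(P''|P')\le54d\delta+\nu.\tag{6}$$

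*Step 3: Comparison under the actual noise.* For a subspace $G$ put
$$f_1(G)=H(P'|P,Z\bmod G),\qquad f_2(G)=H(P|P',Z\bmod G).$$
Both are nondecreasing in $G$, and
$$H(Z|P,Z\bmod G)-\dim(V'\cap G)=f_1(G)-f_2(G).\tag{7}$$
For $G=\mathbb F^{\mathcal T^+}$, the expectation of (7) is $(2\nu-\delta)/4$ by (5). Lemma 2(b) therefore gives
$$\mathbb E[f_1(\mathcal G)-f_2(\mathcal G)]\le\frac{2\nu-\delta}4+\mathbb Ef_2(\mathbb F^{\mathcal T^+})-\mathbb Ef_2(\mathbb F^{\mathcal T^-}).\tag{8}$$

Given $P'$, the values $\xi_e$ of $Z$ at the left ends of the edges are independent and uniform, and they determine $Z$. Observing $Z$ outside $\mathcal T$ reveals exactly the $\xi_e$ of the edges not contained in $\mathcal T$.

Obtain $\mathcal T^-$ by thinning $\mathcal T^+$. Each edge inside $\mathcal T^+$ is lost with probability $1-(1-b)^4\le4b$. The drop in $f_2$ is the conditional information that the lost $\xi_e$ carry about $P$. By their independence and Shearer's inequality, its expectation is at most $4bH(P|P')$.

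By (6), the right side of (8) is thus at most
$$\frac{2\nu-\delta}4+\frac{54d\delta+\nu}{250d}\le\nu .$$
Since $\mathbb E\dim(V'\cap\mathcal G)\le n\Psi$, the lemma follows from (7). ∎

### C. Arbitrary Codes

Write $C_2=c_2+r$ and $J_1=\phi(N,W)$. Assume that $C_1\le c_1+\gamma$ and
$$I(X;J_1,J_2)>n(\log|\mathcal X|-\gamma).$$
We show that $r>(\mu-\Psi)\log p-1$ for suitable $m$ and $\gamma$.

*Step 1: Consequences of the rate constraints.* The assumption gives $H(X|J_1,J_2)\le\gamma n$ and $H(X)\ge n(\log|\mathcal X|-\gamma)$. Thus any group of components of $X$, conditioned on any of the others, has entropy within $\gamma n$ of its maximum.

The chain $(N,U)-\Theta-Y_2$ is Markov, and $J_2$ is a function of $Y_2$. Hence $I(J_1;N,U|Y_2)$ and $I(J_1;N,U|\Theta,J_2)$ are both at least $n(c_1-2\gamma)$. Since $H(J_1)\le n(c_1+\gamma)$,
$$I(J_1;Y_2)\le3\gamma n,\qquad H(J_1|X,J_2)\le3\gamma n.\tag{9}$$
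Then $H(\Theta|J_2)\le H(\Theta|J_1,J_2)+I(J_1;Y_2)\le4\gamma n$, so that
$$H(J_2|\Theta)=H(J_2)-H(\Theta)+H(\Theta|J_2)\le n(r+5\gamma).$$
Together with (9), this yields
$$H(J_1,J_2|X)\le n(r+8\gamma).\tag{10}$$

Next, $\pi W$ is a function of $(N,Y_2)$, and given this pair, $W$ and $U$ determine each other. As $J_1$ is a function of $(N,W)$,
$$\begin{aligned}
H(W|N,J_1,\pi W)&\le H(U|N,J_1,Y_2)+I(W;Y_2|N,\pi W)\\
&\le\gamma n+n\log|\Gamma|-H(U|N,\Theta)\ \le\ 2\gamma n.
\end{aligned}\tag{11}$$

*Step 2: Resampling the interference.* Let $\Omega=(X,J_1,J_2)$. Let $Z'$ be a conditionally independent copy of $Z$ given $\Omega$, and put $W'=(D(N),U)+\iota(Z')$. Then $(N,W')$ has the same law as $(N,W)$, and $\phi(N,W')=J_1$. We claim that
$$I(W;Z,Z'|N)\le\eta n,\qquad \eta=\frac{4d\log p+\gamma}m+7\gamma+\omega_{M_1}(7\gamma),\tag{12}$$
where $M_1=(m|\Gamma|)^2$.

By the Markov chain of Step 1 and by (9),
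$$\begin{aligned}
I(Z,Z';N,U|\Theta)&=H(Z,Z'|\Theta,J_2)-H(Z,Z'|X,J_2)\\
&\le2H(Z|X,J_2)-2H(Z|\Omega)\le6\gamma n .
\end{aligned}$$
Therefore
$$H(N,U|\Theta,Z,Z')\ge n(c_1-7\gamma).\tag{13}$$
Apply Fact 4 conditionally on $(D,Z,Z')$. It couples $N$ to a uniform sequence $\tilde N$ that is independent of $(D,Z,Z')$. Since $H(Z,Z')\le4dn\log p$, Shearer's inequality gives
$$H(D(\tilde N)|\tilde N,Z,Z')\ge\frac1mH(D|Z,Z')\ge n\log|\Gamma|-\frac nm(4d\log p+\gamma).$$
At each disagreement, record both indices and both table entries. Given this record, $N$ and $\tilde N$ determine each other, and so do $D(N)$ and $D(\tilde N)$. Replacing $\tilde N$ by $N$ thus costs at most $n\omega_{M_1}(7\gamma)$.

Adding the bound on $H(U|N,\Theta,Z,Z')$ that follows from (13), we get
$$H(W|N,Z,Z')=H(D(N),U|N,Z,Z')\ge n(\log|E|-\eta),$$
which proves (12).

*Step 3: A random walk that preserves $J_1$.* Put $W_0=W$ and $W_1=W'$. Draw $W_2,W_3,\dots$ successively from the conditional law of $W'$ given $(N,W)$, using fresh randomness. Given $N$, this is a stationary Markov chain, and $\phi(N,W_t)=J_1$ for all $t$.

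Let $\mathcal F_0=W_0$, and let $\mathcal F_s=(\Omega,Z,Z',W_1,\dots,W_s)$ for $s\ge1$. By (12), stationarity and the Markov property, $I(W_{s+1}-W_s;\mathcal F_s|N)\le\eta n$. The chain rule gives
$$I(W_t-W_s;\mathcal F_s|N)\le(t-s)\eta n,\qquad 0\le s\le t.\tag{14}$$

Let $h_t=H(W_t-W_0|N)$, which lies in $[0,n\log|E|]$. For any integer $k\ge1$, some $t\in\{1,2,4,\dots,2^{k-1}\}$ satisfies $h_{2t}-h_t\le n\log|E|/k$. Fix this $t$ and set
$$\Sigma=W_t-W_0,\quad \Sigma'=W_{2t}-W_t,\quad \Lambda=\Sigma+\Sigma',\quad \theta=\frac{\log|E|}k+2^k\eta .$$
By (14), $I(\Sigma;\Sigma'|N)\le\theta n$, and
$$I(\Lambda;\mathcal F_t|N)=h_{2t}-h_t+I(\Sigma';\mathcal F_t|N)\le\theta n.\tag{15}$$
The triple $(N,W_0,\pi\Sigma)$ determines $\phi(N,W_t)$ and $\pi W_t$. So (11), stationarity and (14) give
$$H(\Sigma|\pi\Sigma,N)\le H(\Sigma|\pi\Sigma,W_0,N)+I(\Sigma;W_0|N)\le(2\gamma+\theta)n.\tag{16}$$

*Step 4: Extracting a subgroup.* Apply Fact 3 to $(\Sigma,\Sigma')$ for each value of $N$. Its right side averages to at most $5\theta n$. Fact 2 then provides a subgroup $V\le E^n$, depending only on $(N,\Lambda)$, with
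$$\mathbb E\,\mathrm d[(\Sigma|N,\Lambda);\mathrm{Unif}(V)]\le5c\theta n,\qquad c=c_*(pq_1\cdots q_d)^3 .$$
For any $E^n$-valued $\xi$ and any subgroup $V$,
$$2\,\mathrm d[\xi;\mathrm{Unif}(V)]=2H(\xi\bmod V)+\log|V|-H(\xi).$$
Moreover, $H(\xi)\le H(\xi\bmod V)+\log|V|$ and $H(\pi\xi)\le H(\xi\bmod V)+\log|\pi V|$. Hence both $H(\xi\bmod V)$ and $\log|V\cap\ker\pi|-H(\xi|\pi\xi)$ are at most $2\,\mathrm d[\xi;\mathrm{Unif}(V)]$. With (16), this gives
$$H(\Sigma\bmod V|N,\Lambda)\le10c\theta n,\tag{17}$$
$$\mathbb E\log|V\cap\ker\pi|\le\big(2\gamma+(10c+1)\theta\big)n.\tag{18}$$

Put $P=\iota(Z)\bmod V$ and $T=(Z',W_t-W_1)$. Since
$$\Sigma=\iota(Z')-\iota(Z)+(W_t-W_1),$$
inequality (17) implies $H(P|\Omega,\Lambda,T)\le10c\theta n$.

We have $I(Z;T|\Omega)=0$. Indeed, $Z'$ is independent of $Z$ given $\Omega$, and the walk after time one depends on the past only through $(N,W_1)$, which is a function of $(\Omega,Z')$. By (15),
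$$I(Z;T|\Omega,\Lambda)\le I(Z;T|\Omega)+I(Z;\Lambda|\Omega,T)\le\theta n .$$
Thus $H(P|\Omega,\Lambda)\le(10c+1)\theta n$, and (10) yields
$$H(P|X,\Lambda)\le n\big(r+8\gamma+(10c+1)\theta\big).\tag{19}$$

*Step 5: Applying the bound for group codes.* Let $\Xi=(N,U,D,\Lambda)$, which determines $V$. Compare the law of $(S,O,Z)$ given $\Xi$ with the product law of Lemma 4. By Step 1 and (15), the conditional relative entropy is at most
$$\gamma n+I(S,O,Z;\Lambda|N,U,D)\le(\gamma+\theta)n .$$
Fact 4 couples $(S,O,Z)$ to a triple $(\tilde S,\tilde O,\tilde Z)$ that has the product law and is independent of $\Xi$.

Record both triples at each disagreement. The number $M_2$ of labels does not depend on $m$. The record determines $\iota(\tilde Z)-\iota(Z)$, and it makes $(S,O)$ and $(\tilde S,\tilde O)$ determine each other. Hence
$$H(\iota(\tilde Z)\bmod V|\tilde S,\tilde O,\Xi)\le H(P|X,\Lambda)+n\omega_{M_2}(\gamma+\theta).$$
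Apply Lemma 4 for each value of $\Xi$, and use (18) and (19). We obtain
$$(\mu-\Psi)\log p\le r+10\gamma+(20c+2)\theta+\omega_{M_2}(\gamma+\theta).$$

The numbers $c$, $|E|$ and $M_2$ do not depend on $k$, $m$, $\gamma$ or $n$. Choose first $k$ large, then $m$ large, and then $\gamma$ small, so that the last three terms sum to less than one. All bounds are explicit once an integer value of the absolute constant $c_*$ is fixed, so these choices are computable. Then $r>(\mu-\Psi)\log p-1$, which proves Theorem 2(b). ∎

## VI. Concluding Remarks

Conditional independence of the relay outputs gives the oblivious CRAN a computable capacity [1]. Without it, and already with two relays, no computable expression stays within a bounded distance of the capacity. Further capacity theorems of the usual form must therefore restrict the channel.

The channels constructed here have very large alphabets. Our result does not exclude a formula for binary or Gaussian channels, nor descriptions with unbounded auxiliary alphabets and alternating quantifiers, such as those of [27]. It also leaves open whether a single instance can have a capacity that is an uncomputable real number.
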